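\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\eps{\varepsilon}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\1{{\mathbf 1}}
\def\re{{\mathrm e}}
\newcommand{\ud}{{\mathrm d}}

\title{Limit laws for rank-driven processes and for\\ the Bak--Sneppen model on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a rank-driven process, $N$ values in $[0,1]$ evolve by the repeated replacement of $K$ of them, selected at random by rank, with independent uniform values. Grinfeld, Knight and Wade proved that, under four conditions on the selection rule, there is a threshold $s^*$ and a typical value is asymptotically uniform on $[s^*,1]$. We treat every selection rule. At time $t$ the empirical distribution is within expected Wasserstein distance $6\sqrt{K/N}+4N/(Kt)$ of an explicit law, and both terms are optimal up to constants. We then show that the same conclusions, and the same formula for $s^*$, hold for the Bak--Sneppen model itself. On every finite transitive graph its stationary marginals approach a product of uniform laws at a polynomial rate, with constants depending only on the degree, and the threshold is determined by the local geometry. On every infinite transitive graph the avalanche transition is sharp, and critical avalanches are finite, with tails between two powers. Sharpness and convergence, without a rate, were recently obtained for $\Z^d$ by H\'enard.
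\end{abstract}

\section{Introduction}

In the evolution model of Bak and Sneppen \cite{bs}, $N$ species sit on a cycle and each carries a fitness in $[0,1]$. At every step the least fit species and its two neighbours receive fresh independent $U[0,1]$ fitnesses, where $U[a,b]$ denotes the uniform law on $[a,b]$. In the anisotropic version the left neighbour is spared. No parameter is tuned, and yet for large $N$ a typical equilibrium fitness is close to $U[s^*,1]$ for a non-trivial threshold $s^*$.

Grinfeld, Knight and Wade \cite{gkw1,gkw2} proposed to imitate the effect of the geometry by a \emph{rank-driven process}, in which the ranks of the $K$ values to be replaced are sampled afresh at each step from a fixed distribution. Let $G_N$ be the distribution function of one of the selected ranks, and put
\begin{equation}\label{formula}
s^*=\lim_{n\to\infty}\lim_{N\to\infty}G_N(n).
\end{equation}
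Theorem 3.1 of \cite{gkw2} states that the mean equilibrium number of values below $s$ has a finite limit for $s<s^*$ and diverges for $s>s^*$. It requires two positivity conditions, (A1) and (A3), and a convergence condition, (A2). Theorem 3.2 there states that a typical value converges in law to $U[s^*,1]$. It also requires (A4), that $G_N$ be linear beyond a fixed rank, with uniformly small relative error. Both theorems fix $K$ and let $t\to\infty$ before $N\to\infty$. Veerman and Prieto \cite{vp} considered general rules, but for an approximate dynamics in which the values are assumed independent. On numerical evidence, it was suggested in \cite{gkw1} that (\ref{formula}) also gives the Bak--Sneppen threshold, if $G_N$ is taken from the equilibrium of that model.

Rigorous work on the Bak--Sneppen model proceeds through its avalanches. Meester and Znamenski \cite{mz1,mz2} showed that the limit on the cycle is a product of uniform laws, provided that infinite avalanches appear as soon as the mean avalanche range is infinite. Gillett, Meester and Nuyens \cite{gmn} defined these two critical values on a general transitive graph and recorded the belief that they are equal. H\'enard \cite{h1} has now proved this \emph{sharpness} for the nearest-neighbour model on $\Z^d$, together with convergence to the product law on tori, stated without a rate. He remarks that parts of his argument extend to suitable Cayley graphs under further assumptions. For the anisotropic model on $\Z$ he also proved \cite{h2} that critical avalanches are finite, and gave a polynomial lower bound for their tail.

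Our first aim is to remove the hypotheses from the theorems of \cite{gkw2}. Theorem \ref{thm:rate} is an optimal estimate that holds for all $N$, $K$, $t$ and all selection rules. It identifies every possible limit law. Theorem \ref{thm:threshold} locates the threshold for every rule and decides the case $s=s^*$.

Our second aim is to carry these conclusions over to the Bak--Sneppen model. Theorem \ref{thm:finite} gives the product law, with a polynomial rate, on all finite transitive graphs. Theorem \ref{thm:infinite} proves sharpness on all infinite transitive graphs, and bounds the critical tail by a power from both sides. Theorem \ref{thm:link} proves (\ref{formula}). To our knowledge the rate, the polynomial upper bound at criticality and the formula are new even in one dimension.

Section \ref{sec:warm} sets up notation and treats the example that will show our rate to be optimal. Sections \ref{sec:general} and \ref{sec:bs} state the results, and Section \ref{sec:open} lists some questions that remain. The proofs are in Sections \ref{sec:proofs1} and \ref{sec:proofs2}. The Appendix, Section \ref{sec:app}, contains the geometric inequality that lets us handle arbitrary transitive graphs.

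\section{Warm-up example: Replace a block of ranks}\label{sec:warm}

Fix $1\le K\le N$. A \emph{selection rule} is the law of a random $K$-element subset $R$ of $\{1,\dots,N\}$. The rank-driven process $X_t^{(1)}\le\dots\le X_t^{(N)}$ starts from an arbitrary state in $[0,1]^N$. At each step we sample an independent copy of $R$, replace the values with those ranks by independent $U[0,1]$ values, and reorder. Put
\[
A(n)=|R\cap\{1,\dots,n\}|,\qquad G_N(n)=\E A(n)/K,\qquad C_t(s)=|\{n:X_t^{(n)}\le s\}|.
\]
As observed in \cite{gkw2}, $C_t(s)$ is a Markov chain. Indeed,
\begin{equation}\label{inc}
C_{t+1}(s)=C_t(s)+B_{t+1}-A_{t+1}(C_t(s)),
\end{equation}
where the $B_t$ are $\mathrm{Bin}(K,s)$, the $A_t(\cdot)$ are copies of $A(\cdot)$, and all of these are independent. The mean increment from state $n$ is $K(s-G_N(n))$. For $s\in(0,1)$ the chain converges in law as $t\to\infty$, by Lemma \ref{lem:erg} below. We write $C^N(s)$ for a variable with the limit law.

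Suppose that $R$ is a uniformly chosen block of $K$ consecutive ranks, counted modulo $N$. Then $G_N(n)=n/N$.

\begin{proposition}\label{prop:block}
For the block rule with $K\le N/4$ and $s\in[1/4,3/4]$, the variable $C^N(s)$ has mean $Ns$ and variance at least $NK/64$.
\end{proposition}

\begin{proof}
In the stationary chain let $Z=C^N(s)-Ns$, and let $\zeta$ be the next increment. Then $\E[\zeta\mid Z]=-KZ/N$, so $\E Z=0$. The identity $\E(Z+\zeta)^2=\E Z^2$ gives $\E Z^2=N\E\zeta^2/(2K)$. For each $n$, with probability at least $1-2K/N\ge1/2$ the block lies entirely in $\{1,\dots,n\}$ or entirely outside it. In that case $\zeta$ is $B-K$ or $B$, whose second moments are at least $K^2/16$. Hence $\E\zeta^2\ge K^2/32$.
\end{proof}

So the proportion of values below $s$ fluctuates by about $\sqrt{K/N}$. We shall see that, on average over $s$, no rule does worse.

\section{General selection rules}\label{sec:general}

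Our first theorem says that the $n$th smallest value is typically close to $G_N(n)$. Define
\[
L_t=\frac1N\sum_{n=1}^N\bigl|X_t^{(n)}-G_N(n)\bigr|.
\]
This is the $L^1$-Wasserstein distance between the empirical distribution at time $t$ and the law $\nu_N=N^{-1}\sum_{n=1}^N\delta_{G_N(n)}$.

\begin{theo}\label{thm:rate}
\begin{itemize}
\item[(a)] For all $N$ and $K$, all selection rules, all initial states and all $t\ge1$,
\[
\E L_t\le6\sqrt{\frac KN}+\frac{4N}{Kt}.
\]
\item[(b)] There is an absolute constant $c>0$ with the following property. Whenever $K\le N/4$, some rule has $\lim_{t\to\infty}\E L_t\ge c\sqrt{K/N}$, and some rule and initial state have $\E L_t\ge N/(8Kt)$ for all $t\ge N/K$.
\end{itemize}
\end{theo}

\begin{cor}\label{cor:law}
Take any sequence of rules and times with $K/N\to0$ and $Kt/N\to\infty$ as $N\to\infty$. Let $\nu$ be a law on $[0,1]$ with quantile function $q$. The following are equivalent.
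\begin{itemize}
\item[(i)] A uniformly chosen value converges in law to $\nu$.
\item[(ii)] The empirical distribution converges weakly to $\nu$, in probability.
\item[(iii)] $G_N(\lceil xN\rceil)\to q(x)$ at every continuity point $x\in(0,1)$ of $q$.
\end{itemize}
\end{cor}

The bound in Theorem \ref{thm:rate}(a) decreases in $t$, so the corollary also covers the iterated limit of \cite{gkw2}. In particular the limit law is $U[s^*,1]$ if and only if
\begin{equation}\label{linear}
G_N(\lceil xN\rceil)\to s^*+(1-s^*)x\qquad\text{for all }x\in(0,1).
\end{equation}
This one condition replaces (A1)--(A4). Every $\nu$ occurs as a limit: take $K=1$ and $G_N(n)=q(n/N)$ for $1\le n<N$.

For the threshold we extend (\ref{formula}) to all sequences of rules by setting
\[
s^*=\lim_{n\to\infty}\liminf_{N\to\infty}G_N(n).
\]

\begin{theo}\label{thm:threshold}
Fix $K$ and $s\in(0,1)$. For any sequence of rules,
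\[
\sup_N\E C^N(s)<\infty\quad\text{if and only if}\quad s<s^*.
\]
If $A(n)$ converges in law as $N\to\infty$ for each $n$, then $\lim_N\E C^N(s)$ exists in $[0,\infty]$.
\end{theo}

\begin{rmk}
Condition (A2) of \cite{gkw2} makes the factorial moments of $A(n)$ converge, so it implies the hypothesis in the last sentence.
\end{rmk}

\section{Detailed example: The Bak--Sneppen model}\label{sec:bs}

Fix $K\ge2$. By a \emph{transitive graph} $H$ we mean a simple directed graph on a vertex set $V$, of size $N\le\infty$, with three properties. It is connected when directions are ignored; every vertex has $K-1$ out-neighbours and $K-1$ in-neighbours; and its automorphisms act transitively on $V$. An undirected graph is included by giving each edge both directions. The directed cycle gives the anisotropic model.

Let $\Lambda(x)$ consist of $x$ and its out-neighbours, and fix a root $o$. The \emph{ball of radius $r$} is the rooted subgraph induced by the vertices reachable from $o$ in at most $r$ steps.

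A Bak--Sneppen step finds the site $Z$ of least fitness, with ties broken at random, and gives independent $U[0,1]$ fitnesses to the sites of $\Lambda(Z)$. For finite $H$ this chain has a unique stationary law (Lemma \ref{lem:doeblin}). We write $X=(X(z))_{z\in V}$ for a sample from it.

On any $H$, start with fitness $0$ at $o$ and $1$ elsewhere. The \emph{$s$-avalanche} runs until the first time $D(s)\in\{1,2,\dots,\infty\}$ at which all fitnesses exceed $s$. Its \emph{range} $S(s)$ is the number of sites that it updates, so that $S(s)\le KD(s)$.

From now on $c$ and $C$ denote positive finite constants that depend only on $K$ and may change from line to line. Put $\beta=1/(768K^4)$.

\begin{theo}\label{thm:finite}
Each transitive graph $H$ has a threshold $s_H\in[0,1-c]$ such that the following hold.
\begin{itemize}
\item[(a)] If $H$ is finite and $z_1,\dots,z_k$ are distinct sites, then
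\[
\bigl\|\mathrm{Law}(X(z_1),\dots,X(z_k))-U[s_H,1]^{\otimes k}\bigr\|_{\rm TV}\le CkN^{-\beta}.
\]
\item[(b)] If $H$ and $H'$, finite or infinite, have at least $r$ vertices each and have isomorphic balls of radius $r$, then $|s_H-s_{H'}|\le Cr^{-\beta}$.
\end{itemize}
\end{theo}

For example, on the torus $(\Z/\ell\Z)^d$ any $k$ fitnesses are within total variation distance $Ck\ell^{-\beta}$ of $U[s_{\Z^d},1]^{\otimes k}$. Since $K$ of the $N$ fitnesses are always fresh, the left side in (a) is at least $Ks_H/N$. The proof gives $s_H\ge c$ for large $N$, so the error is indeed polynomial in $N$.

On an infinite graph, $s_H$ is the critical value for avalanches in either of the senses of \cite{gmn}.

\begin{theo}\label{thm:infinite}
Let $H$ be any infinite transitive graph. Then $s_H\ge c$, and the following hold.
\begin{itemize}
\item[(a)] For $s<s_H$, all moments of $D(s)$ are finite, and $c\le(s_H-s)\,\E S(s)\le C$.
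\item[(b)] For $s>s_H$, $\P[S(s)=\infty]>0$.
\item[(c)] For all $k\ge1$, $\P[S(s_H)\ge k]\ge ck^{-C}$ and $\P[D(s_H)\ge k]\le Ck^{-c}$.
\end{itemize}
\end{theo}

Since $S\le KD$, part (c) bounds the tails of both range and duration from both sides. In particular, critical avalanches are almost surely finite.

We now connect the two models. For finite $H$, let $R$ be the set of ranks in $X$ of the sites of $\Lambda(Z)$. Its law is a selection rule, and defines the \emph{associated} rank-driven process of \cite{gkw1}. Define $A(n)$ and $G_N$ from this rule, and let $C^N(s)=|\{z:X(z)\le s\}|$. We say that graphs $H_N$ \emph{converge locally} to $H$ if, for each $r$, their balls of radius $r$ are eventually isomorphic to that of $H$.

\begin{theo}\label{thm:link}
Let finite transitive graphs $H_N$, with $N\to\infty$ vertices, converge locally to an infinite transitive graph $H$.
\begin{itemize}
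\item[(a)] $\lim_N\E C^N(s)$ exists, and is finite if and only if $s<s_H$.
\item[(b)] The limits in (\ref{formula}) exist, $s^*=s_H$, and (\ref{linear}) holds.
\end{itemize}
Consequently the associated rank-driven processes have the same threshold $s_H$, and the same limit law $U[s_H,1]$, as the Bak--Sneppen model.
\end{theo}

\section{Further remarks and open problems}\label{sec:open}

\subsubsection*{Exponents}
The exponents in Theorems \ref{thm:finite} and \ref{thm:infinite} are very poor, and we do not determine the true ones. Some better constants are known on lattices. H\'enard's bound on the mean range in $\Z^d$ does not deteriorate with $d$ \cite{h1}, and for the anisotropic model on $\Z$ he obtains the lower bound $ck^{-1/2}$ in Theorem \ref{thm:infinite}(c) \cite{h2}. Can $\beta$ be taken independent of $K$?

\subsubsection*{Relaxation}
Theorem \ref{thm:rate} shows that the empirical distribution of any rank-driven process settles in time of order $N/K$. Our Bak--Sneppen results concern equilibrium only. How long does that model take, on a general transitive graph, to approach $U[s_H,1]$?

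\section{General rules: Proofs for Section \ref{sec:general}}\label{sec:proofs1}

\subsection{Overview}

We compare $C_t(s)$ with a reflected random walk, using only the monotonicity of $A(\cdot)$. The resulting estimate is uniform in the rule, and both theorems follow from it.

\subsection{The counting chain}

\begin{lm}\label{lem:erg}
For $s\in(0,1)$ the chain $C_t(s)$ has a unique stationary law, to which it converges from every initial state.
\end{lm}

\begin{proof}
Let $n_1=\min\{n:G_N(n)>0\}$. For $n<n_1$ we have $A(n)=0$, so the chain can stay at $n$ or move up by one. For $n\ge n_1$ we have $A(n)\le n-n_1+1$ and $\P[A(n)\ge1]>0$, so the chain can move down without passing $n_1-1$. Thus $n_1-1$ is aperiodic and accessible from every state.
\end{proof}

The next lemma uses Lindley's recursion and Kingman's exponential bound from queueing theory; see \cite{asm}.

\begin{lm}\label{lem:tail}
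Let $0\le m\le N$ and $\delta>0$. Suppose that $G_N(m)\ge s+\delta$ and put $W_t=C_t(s)-m$, or suppose that $G_N(m)\le s-\delta$ and put $W_t=m-C_t(s)$. In either case,
\begin{align*}
\E W_t^+&\le K+\frac K{2\delta}&&\text{for }t\ge\frac{2N}{K\delta},\\
\limsup_{t\to\infty}\P[W_t>K+y]&\le\re^{-4\delta y/K}&&\text{for }y\ge0.
\end{align*}
\end{lm}

\begin{proof}
Put $\zeta_t=B_t-A_t(m)$ in the first case and $\zeta_t=A_t(m)-B_t$ in the second. These variables are i.i.d., with mean at most $-K\delta$ and variance at most $K^2/2$. If $W_t\ge0$, then (\ref{inc}) and monotonicity of $A_{t+1}$ give $W_{t+1}\le W_t+\zeta_{t+1}$. If $W_t<0$, then $W_{t+1}\le K$. With $\Sigma_t=\zeta_1+\dots+\zeta_t$, iteration gives
\[
W_t\le\max\{N+\Sigma_t,\ K+M_t\},\qquad M_t=\max_{0\le j<t}(\Sigma_t-\Sigma_{t-j}).
\]
By Hoeffding's lemma, $\E\re^{\lambda\zeta_1}\le\exp(-\lambda K\delta+\lambda^2K^2/4)$, which equals $1$ at $\lambda=4\delta/K$. The maximal inequality for nonnegative supermartingales, applied to the reversed walk, gives $\P[M_t>y]\le\re^{-4\delta y/K}$. As $\Sigma_t\to-\infty$, the second claim follows. Also $\E M_t\le K/(4\delta)$.

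For $t\ge2N/(K\delta)$ we have $N+\E\Sigma_t\le-K\delta t/2$. The inequality $(y-b)^+\le y^2/(4b)$ for $b>0$ then gives
\[
\E(N+\Sigma_t)^+\le\frac{\mathrm{Var}\,\Sigma_t}{2K\delta t}\le\frac K{4\delta}.
\]
This proves the first claim.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:rate} and \ref{thm:threshold}}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
For real $s$ let $Q(s)=|\{1\le n\le N:G_N(n)\le s\}|$. Both $X_t^{(n)}$ and $G_N(n)$ are nondecreasing in $n$, so
\begin{equation}\label{area}
NL_t=\int_0^1|C_t(s)-Q(s)|\,\ud s.
\end{equation}

(a) Take $\delta=\sqrt{K/N}+2N/(Kt)$. Apply Lemma \ref{lem:tail} with $m=Q(s+\delta)+1$ and with $m=Q(s-\delta)$. If $s+\delta\ge1$ or $s-\delta<0$, the corresponding bound on $\E W_t^+$ is trivial. We obtain
\[
\E|C_t(s)-Q(s)|\le Q(s+\delta)-Q(s-\delta)+1+2K+K/\delta.
\]
Each $n$ contributes at most $2\delta$ to the integral of $Q(s+\delta)-Q(s-\delta)$. Hence $\E L_t\le2\delta+3K/N+K/(N\delta)$, which gives (a).

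(b) For the block rule, $Q(s)=\lfloor Ns\rfloor$. Let $s\in[1/4,3/4]$ and $Y=|C^N(s)-Q(s)|$. For integers $j\ge1$, use Lemma \ref{lem:tail} with $\delta=j/N$, $y=j$, and with $m=Q(s)+j+1$ and $m=Q(s)-j$. This gives
\[
\P[Y>2j+K+1]\le2\re^{-4j^2/(NK)}.
\]
So $\E Y^4$ is at most an absolute constant times $(NK)^2$. By Proposition \ref{prop:block}, $\E Y^2\ge NK/64$. H\"older's inequality gives $\E Y\ge(\E Y^2)^{3/2}(\E Y^4)^{-1/2}$, and (\ref{area}) yields the first assertion.

For the second, take $R=\{1,\dots,K\}$ and start with all values at $0$. For $s<1$ we have $Q(s)<K\le N/2$ and $\E C_t(s)\ge N-Kt(1-s)$. Therefore, for $t\ge N/K$,
\[
N\,\E L_t\ge\int_0^1\bigl(N/2-Kt(1-s)\bigr)^+\ud s=\frac{N^2}{8Kt}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:law}]
Since $\E L_t\to0$, each of (i) and (ii) is equivalent to weak convergence of $\nu_N$ to $\nu$. The quantile function of $\nu_N$ is $x\mapsto G_N(\lceil xN\rceil)$, so this is equivalent to (iii).
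\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Let $s<s^*$. There are $m$ and $\delta>0$ with $G_N(m)\ge s+\delta$ for all large $N$. By Lemma \ref{lem:tail}, the $C^N(s)$ have uniformly exponential tails, and hence bounded means.

By a diagonal argument there is a subsequence along which $\limsup_NG_N(n)\le s^*$ for every $n$. We claim that $\E C^N(s)\to\infty$ along any such subsequence when $s\ge s^*$. If $s>s^*$, apply Lemma \ref{lem:tail} with $\delta=(s-s^*)/2$. It gives $\liminf\E C^N(s)\ge m-K-K/(2\delta)$ for every $m$.

If $s=s^*$, take $0<r<s^*$. Stationarity of the second moment in (\ref{inc}) gives
\[
2K\,\E\bigl[C^N(r)\bigl(G_N(C^N(r))-r\bigr)\bigr]=\E\bigl[(B-A(C^N(r)))^2\bigr]\ge Kr(1-r).
\]
By uniform integrability, $\liminf\E C^N(r)\ge r(1-r)/(2(s^*-r))$ along the subsequence. As $\E C^N(s^*)\ge\E C^N(r)$, the claim follows on letting $r\uparrow s^*$.

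Finally, suppose that each $A(n)$ converges in law. Then the subsequence can be the whole sequence, which settles $s\ge s^*$. For $s<s^*$, the transition probabilities converge to those of a chain on $\{0,1,\dots\}$ with bounded jumps. Every subsequential limit law of $C^N(s)$ is stationary for that chain. The proof of Lemma \ref{lem:erg} applies to it, with $n_1<\infty$ because $s^*>0$, and shows that some state is accessible from all others. So the stationary law is unique. Hence $C^N(s)$ converges in law, and the means converge by uniform integrability.
\end{proof}

\section{Proofs for Section \ref{sec:bs}}\label{sec:proofs2}

\subsection{Overview}

We pass to the scale $u=-\log(1-s)$, in which fresh fitnesses are $\mathrm{Exp}(1)$, and write $S(u)$ and $D(u)$ accordingly. Put
\[
\chi(u)=\E S(u),\qquad\psi(u,h)=\E[1-\re^{-hS(u)}],\qquad a=32K^4,
\]
so that $\beta=1/(24a)$. All avalanches are read from one trajectory, so $S(u)$ and $D(u)$ are nondecreasing in $u$. Also $S(0)=K$ and $D(0)=1$.

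Section \ref{sec:level} describes how the avalanche changes with $u$. This hierarchy goes back to Maslov \cite{maslov} and was made rigorous in \cite{mz2}; we derive the form that we need. Section \ref{sec:locate} locates the threshold. The strategy of Lemma \ref{lem:explode}, which turns an overlap estimate into a differential inequality for a Laplace transform, is that of H\'enard \cite{h1}. Our overlap estimate holds on finite as well as infinite graphs, and this is what yields a rate. Section \ref{sec:stat} treats the stationary state using the locking thresholds of \cite{mz1}, and Section \ref{sec:finish} completes the proofs.

\subsection{The level equation}\label{sec:level}

Let $\xi_j$ be the set of sites updated in the first $j$ steps. The \emph{record} of the $u$-avalanche is the sequence $\omega(u)=(\xi_1,\dots,\xi_{D(u)})$, and $\xi=\xi(u)$ is the union of its terms. We use three elementary facts.

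\begin{itemize}
\item[(F1)] If at most $n$ fitnesses are $\le u$, and the next $Kn$ fresh values exceed $u$, then after $n$ steps all fitnesses exceed $u$. So $S(u)<\infty$ implies $D(u)<\infty$ almost surely. On a finite graph, the time until all fitnesses exceed $u$ has an exponential tail, uniformly in the initial state and in bounded $u$.
\item[(F2)] Given a finite record $\omega(u)$, the final fitnesses on $\xi$ are independent with law $u+\mathrm{Exp}(1)$. Indeed, until time $D(u)$ the dynamics uses a fresh value $E$ only through $\min(E,u)$.
\item[(F3)] The law of $S(u)\wedge r$, and that of the first $r$ steps, depend only on the ball of radius $r$.
\end{itemize}

For records $\omega$ and $\omega'$, with $\omega$ finite, put
\[
\omega*\omega'=(\xi_1,\dots,\xi_D,\ \xi\cup\xi_1',\ \xi\cup\xi_2',\dots).
\]
Below, $\omega'$ is an independent copy of $\omega$, with range $S'$ and duration $D'$. Independently, $\gamma_x$ is a uniformly distributed automorphism taking $o$ to $x$; see Section \ref{sec:app}. Thus $\gamma_x\omega'$ is the record of an avalanche started at $x$. Put $\Delta_x=|\gamma_x\xi'\setminus\xi|\le S'$. Derivatives in $u$ are right derivatives.

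\begin{lm}\label{lem:level}
Let $f$ be a function of records. Suppose that $H$ is finite and $f$ is bounded by a polynomial in $D$, or that $f$ is one of $S^j\re^{-hS}$, $(S\wedge k)^j$, $(D\wedge k)^j$, where $h>0$. Then $\E f(\omega(u))$ is locally Lipschitz in $u$, and
\begin{equation}\label{level}
\frac{\ud}{\ud u}\E f(\omega)=\E\sum_{x\in\xi}\bigl[f(\omega*\gamma_x\omega')-f(\omega)\bigr].
\end{equation}
Here the sum and $S^j\re^{-hS}$ are read as $0$ when $S=\infty$.
\end{lm}

\begin{proof}
Let $v=u+\delta$. If $\omega(u)$ is infinite, then $\omega(v)=\omega(u)$. Otherwise, by (F2), each site of $\xi(u)$ independently has final fitness in $(u,v]$ with probability $1-\re^{-\delta}$. If no site does, then again $\omega(v)=\omega(u)$. The probability that a given $x$ is the only such site is $\delta+O(S\delta^2)$, and in that case the process continues as an independent $v$-avalanche from $x$. There are two or more such sites with probability $O(S^2\delta^2)$.

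For the listed functions, extending a record changes $f$ by $O(S^{-2})$. For finite $H$, the remaining duration has bounded moments by (F1). In either case,
\[
\E f(\omega(v))-\E f(\omega(u))=\delta\,\E\sum_{x\in\xi(u)}\bigl[f(\omega(u)*\gamma_x\omega'(v))-f(\omega(u))\bigr]+O(\delta^2),
\]
where the expectation on the right is locally bounded. Almost surely $\omega'(v)=\omega'(u)$ for all small $\delta$. Dominated convergence gives (\ref{level}).
\end{proof}

In particular $\psi$ and its $h$-derivatives are locally Lipschitz on $\{h>0\}$. So we may differentiate them from the right along smooth curves on which $u$ increases.

\begin{lm}\label{lem:moments}
For $0\le u<v$ and integers $j\ge1$,
\begin{align}
1/\chi(u)&\le1/\chi(v)+v-u,\label{m1}\\
\E S(u)^2&\le K^2\exp\Bigl(3\int_0^u\chi\Bigr),\label{m2}\\
\E D(u)&\le\exp\Bigl(\int_0^u\chi\Bigr),\qquad\E D(u)^j\le\exp\bigl(j2^jKu\,\E D(u)\bigr).\label{m3}
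\end{align}
If $H$ is finite, then $(\E D)'=\chi\,\E D$.
\end{lm}

\begin{proof}
Put $\bar S=S\wedge k$ and $\bar D=D\wedge k$. In (\ref{level}) there are $S$ terms, in each of which the range grows by at most $S'$ and the duration grows by $D'$. Hence
\[
(\E\bar S)'\le(\E\bar S)^2,\qquad(\E\bar S^2)'\le3\chi\,\E\bar S^2,\qquad(\E\bar D)'\le\chi\,\E\bar D.
\]
Using $S\le KD$ and $(x+y)^j-x^j\le j2^{j-1}(x^{j-1}y+y^j)$, we also get $(\E\bar D^j)'\le j2^jK\,\E\bar D\,\E\bar D^j$. Integrate and let $k\to\infty$. The last statement is (\ref{level}) with $f=D$.
\end{proof}

\subsection{Locating the threshold}\label{sec:locate}

Call an avalanche \emph{large} if $S>2N/3$ when $H$ is finite, and if $S=\infty$ when $H$ is infinite. Let $p(u)$ be the probability that the $u$-avalanche is large.

\begin{lm}\label{lem:explode}
For all $u\ge0$ and $h,\eps>0$,
\begin{equation}\label{explode}
p(u+\eps)\ge\psi(u,h)-ah/\eps.
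\end{equation}
In particular, if $H$ is finite then
\begin{equation}\label{explodeN}
Np(u+\eps)\ge\chi(u)/2-a/\eps.
\end{equation}
\end{lm}

\begin{proof}
Let $\phi(u,h)=1-\E[\re^{-hS(u)};\text{ not large}]$. Then $\phi\ge\psi$ and $\phi(u,0+)=p(u)$. In the level equation for $\phi$ all terms are nonnegative. Keep only the event $\mathcal F$ that $S\le S'$ and neither avalanche is large. On $\mathcal F$ the term for $x$ is at least
\[
\re^{-hS}(1-\re^{-h\Delta_x})\ge h\Delta_x\re^{-h(S+S')}.
\]
The set $\xi'$ is a union of sets $\Lambda(y)$, so Theorem \ref{thm:overlap} applies to $\xi$ and $\xi'$. Together with the symmetry between $S$ and $S'$, it gives
\[
\partial_u\phi\ge\frac h{16K^4}\,\E\bigl[SS'\re^{-h(S+S')};\mathcal F\bigr]\ge\frac ha(\partial_h\phi)^2.
\]
For $0\le w<\eps$ put $h_w=h(1-w/\eps)^2$ and $y=\sqrt{h_w}\,\partial_h\phi(u+w,h_w)$. Then
\[
\frac{\ud}{\ud w}\phi(u+w,h_w)\ge\frac{y^2}a-\frac{2\sqrt h}{\eps}\,y\ge-\frac{ah}{\eps^2}.
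\]
Therefore $\phi(u+\eps,h_w)\ge\phi(u+w,h_w)\ge\psi(u,h)-ah/\eps$. Letting $w\uparrow\eps$ proves (\ref{explode}). For (\ref{explodeN}), take $h=1/N$ and use $1-\re^{-x}\ge x/2$ on $[0,1]$.
\end{proof}

Theorem \ref{thm:finite} is trivial for graphs with $N<2K^4$, where we may take $s_H=0$. So assume that $2K^4\le N\le\infty$, and define
\[
u_H=\inf\{u\ge0:\E S(u)^2\ge\sqrt N\},\qquad s_H=1-\re^{-u_H}.
\]
We use the conventions $\sqrt\infty=\infty$ and $\infty^{-\beta}=0$.

\begin{lm}\label{lem:chi}
We have $1/K-CN^{-\beta}\le u_H\le4a$ and $\chi(u_H)\ge cN^\beta$. For $0<\eps\le u_H$,
\begin{gather}
\frac1{\eps+CN^{-\beta}}\le\chi(u_H-\eps)\le\frac{4a}\eps,\label{chi}\\
\E S(u_H-\eps)^2\le K^2(4a/\eps)^{12a},\qquad\E D(u_H-\eps)\le(4a/\eps)^{4a}.\label{poly}
\end{gather}
\end{lm}

\begin{proof}
Let $u<v<u_H$. If $H$ is finite, Markov's inequality gives $Np(v)\le\frac94N^{-1/2}\le\frac12\le\chi(u)/4$. So (\ref{explodeN}) yields $\chi(u)\le4a/(v-u)$. If $H$ is infinite then $p(v)=0$, and dividing (\ref{explode}) by $h\downarrow0$ yields $\chi(u)\le a/(v-u)$. Taking $u=0$ shows that $u_H\le4a$. Letting $v\uparrow u_H$ gives the upper bound in (\ref{chi}). Then (\ref{poly}) follows from (\ref{m2}) and (\ref{m3}).

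Put $M=\chi(u_H)$. If $H$ is finite then $\E S(u_H)^2=\sqrt N$ by continuity, while
\[
\int_0^{u_H}\chi\le\int_0^{4a}\min(M,4a/w)\,\ud w=4a(1+\log M).
\]
So (\ref{m2}) gives $\sqrt N\le K^2(\re M)^{12a}$, and hence $M\ge cN^\beta$. If $H$ is infinite and $M<\infty$, then (\ref{m1}) and (\ref{m2}) make $\E S^2$ finite somewhat beyond $u_H$, contrary to the definition. So $M=\infty$. The two remaining lower bounds follow from (\ref{m1}) with $v=u_H$.
\end{proof}

The change of scale between $u$ and $s$ is bi-Lipschitz for $u\in[0,4a]$, so we may prove the theorems in the scale $u$.

\subsection{The stationary state}\label{sec:stat}

In this subsection $H$ is finite, and $X_t=(X_t(z))_{z\in V}$ is the Bak--Sneppen chain.

\begin{lm}\label{lem:doeblin}
The chain has a unique stationary law, and converges to it in total variation.
\end{lm}

\begin{proof}
By (F1), with probability at least $\re^{-KN}$ all fitnesses exceed $1$ at some time $\sigma\le N$. A $1$-avalanche then begins. Since in-degrees equal out-degrees, $H$ is strongly connected. So for all $d$ beyond some $d_0$ there is a walk $x_1,\dots,x_d$ from any given site that visits every site and has $x_{i+1}\in\Lambda(x_i)$. With positive probability, the only fresh value $\le1$ in step $i<d$ falls at $x_{i+1}$, and there is none in step $d$. The avalanche then has range $N$ and duration $d$. Take $d=N+d_0-\sigma$. By (F2), the law of $X_{N+d_0}$ dominates a fixed positive multiple of the product of $1+\mathrm{Exp}(1)$ laws, whatever the initial state. This is Doeblin's condition.
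\end{proof}

Fix $u$. The times at which all fitnesses exceed $u$ cut the trajectory into $u$-avalanches. Up to automorphisms these are i.i.d., with $\E D<\infty$ and $\P[D=1]>0$. Let $F_t$ be a bounded, automorphism-invariant function of the current avalanche up to time $t$, and let $F_{(j)}$ be its value after step $j$ of a single avalanche. The renewal theorem gives
\begin{equation}\label{renewal}
\lim_{t\to\infty}\E F_t=\frac1{\E D(u)}\,\E\sum_{j=1}^{D(u)}F_{(j)}.
\end{equation}

Start from i.i.d.\ $\mathrm{Exp}(1)$ fitnesses. Let $Z_t$ and $M_t$ be the position and value of the minimum of $X_t$. Define the \emph{locking thresholds} by $Y_0\equiv0$ and
\[
Y_{t+1}(z)=\begin{cases}0&\text{if }z\in\Lambda(Z_t),\\ \max(Y_t(z),M_t)&\text{otherwise.}\end{cases}
\]
Given $(Z_r,M_r)_{r<t}$, the variables $X_t(z)-Y_t(z)$ are i.i.d.\ $\mathrm{Exp}(1)$. This follows by induction on $t$. Revealing $(Z_t,M_t)$ only conditions the other fitnesses to exceed $M_t$, and the fitness at $Z_t$ is then discarded.

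\begin{lm}\label{lem:lock}
For every site $z$ and every $u\ge0$,
\begin{align*}
\lim_{t\to\infty}\P[Y_t(z)\le u]&\le\frac1N\Bigl(K+\int_0^u\E S(w)^2\,\ud w\Bigr),\\
\lim_{t\to\infty}\P[Y_t(z)>u]&\le\exp\Bigl(-\frac N3\int_0^up(w)\,\ud w\Bigr).
\end{align*}
\end{lm}

\begin{proof}
Once $M_r>u$ for some $r<t$, the set $\{z:Y_t(z)\le u\}$ consists of the sites updated since the last such $r$. That is, it is the set updated so far by the current $u$-avalanche. The law of $Y_t$ is invariant under automorphisms. So by (\ref{renewal}) the two limits are $\E W/(N\,\E D)$ and $\E J/(N\,\E D)$, where
\[
W=\sum_{j=1}^D|\xi_j|,\qquad J=\sum_{j=1}^D(N-|\xi_j|).
\]

Appending $\gamma_x\omega'$ increases $W$ by at most $SD'+W(\omega')$. Hence $(\E W)'\le\E S^2\,\E D+\chi\,\E W$. Since $(\E D)'=\chi\,\E D$, we get $(\E W/\E D)'\le\E S^2$. The ratio starts at $K$, which proves the first bound.

Appending $\gamma_x\omega'$ increases $J$ by $\sum_{j\le D'}\sum_{y\notin\xi_j'}\1\{\gamma_xy\notin\xi\}$. A uniform automorphism sends any $y$ to a uniform site, so $\sum_{x\in V}\P[\gamma_xy\notin\xi\mid\xi]=N-S$. The same sum over $x\in\xi$ is therefore at most $\min(S,N-S)$. It follows that $(\E J)'\le\E[\min(S,N-S)]\,\E J$, and so
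\[
\Bigl(\frac{\E J}{\E D}\Bigr)'\le-\E[(2S-N)^+]\,\frac{\E J}{\E D}\le-\frac{Np}3\,\frac{\E J}{\E D}.
\]
This ratio starts at $N-K$, which proves the second bound.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:finite}, \ref{thm:infinite} and \ref{thm:link}}\label{sec:finish}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
(a) Lemma \ref{lem:lock} and the definition of $u_H$ give
\[
\lim_t\P[Y_t(z)\le u_H]\le(K+4a\sqrt N)/N.
\]
Put $\eps=4a/\chi(u_H)$, which is at most $CN^{-\beta}$. By (\ref{explodeN}), $Np(w)\ge\chi(u_H)/4\ge cN^\beta$ for all $w\ge u_H+\eps$. So Lemma \ref{lem:lock} also gives
\[
\lim_t\P[Y_t(z)>u_H+\eps+y]\le\exp(-cN^\beta y),\qquad y\ge0.
\]
Together these show that $\limsup_t\E\min(1,|Y_t(z)-u_H|)\le CN^{-\beta}$.

The total variation distance between $y+\mathrm{Exp}(1)$ and $u_H+\mathrm{Exp}(1)$ is at most $\min(1,|y-u_H|)$. Condition on $Y_t$, add these bounds over $z_1,\dots,z_k$, and let $t\to\infty$ using Lemma \ref{lem:doeblin}. This proves (a), since $u_H+\mathrm{Exp}(1)$ corresponds to $U[s_H,1]$.

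(b) We may assume that $r$ is large. Put $u=u_H-r^{-\beta}$, which is positive by Lemma \ref{lem:chi}. On $H$, (\ref{chi}) and (\ref{poly}) give $\chi(u)\ge cr^\beta$ and $\E S(u)^2\le Cr^{1/2}$. Hence
\[
\E[S(u)\wedge r]\ge\chi(u)-\E S(u)^2/r\ge cr^\beta.
\]
By (F3) the same lower bound holds on $H'$. The upper bound in (\ref{chi}), applied to $H'$, forces $u_{H'}\le u+Cr^{-\beta}\le u_H+Cr^{-\beta}$. Now exchange $H$ and $H'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Lemma \ref{lem:chi} gives $u_H\ge1/K$, and with (\ref{m3}) it gives (a). Since $\chi(u_H)=\infty$, we have $\psi(u_H,h)/h\to\infty$ as $h\downarrow0$. So (\ref{explode}) gives $p(u_H+\eps)>0$ for every $\eps>0$, which is (b).

For the lower bound in (c) we use the Paley--Zygmund inequality, as in \cite{h2}. Let $k\ge K$ and $u=u_H-1/(2k)$. Then $\chi(u)\ge2k$ by (\ref{chi}), and (\ref{poly}) gives
\[
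\P[S(u_H)\ge k]\ge\frac{\chi(u)^2}{4\,\E S(u)^2}\ge ck^{2-12a}.
\]

For the upper bound, write $\psi_h=\E[S\re^{-hS}]\ge0$ and $\psi_{hh}=-\E[S^2\re^{-hS}]\le0$. Since $0\le\Delta_x\le S'$, we have
\[
\re^{-h(S+\Delta_x)}\ge\re^{-hS}\re^{-hS'},\qquad(S+\Delta_x)\re^{-h(S+\Delta_x)}\ge S\re^{-hS}\re^{-hS'}.
\]
Inserting these in (\ref{level}) gives
\begin{equation}\label{burgers}
\partial_u\psi\le\psi\,\psi_h,\qquad\partial_u\psi_h\ge\psi\,\psi_{hh}.
\end{equation}
Let $m(h)=\psi(u_H,h)$. Fix $0<h\le1/K$, and write $m=m(h)$ and $\eps=h/(2m)$. As $m\ge1-\re^{-hK}\ge hK/2$, we have $\eps\le1/K\le u_H$. Consider the segment
\[
(u_H-\eps+w,\ 2h-2mw),\qquad0\le w\le\eps,
\]
which ends at $(u_H,h)$. On it $\psi\le m(2h)\le2m$, by concavity. By (\ref{burgers}), $\psi$ is nonincreasing and $\psi_h$ is nondecreasing along the segment. So $T=2hS(u_H-\eps)$ satisfies
\[
\E[1-\re^{-T}]\ge m,\qquad\E[T\re^{-T}]\le2hm'(h),\qquad\E T\le16am,
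\]
the last by (\ref{chi}).

For all $y\ge0$ we have $1-\re^{-y}\le y/(32a)+\re^{32a}y\re^{-y}$, as one sees by separating the cases $y\ge32a$ and $y<32a$. Hence $m\le m/2+2\re^{32a}hm'(h)$. In other words $hm'(h)\ge\kappa m(h)$, where $\kappa=\re^{-32a}/4$. Integrating from $h$ to $1/K$ gives $m(h)\le(Kh)^\kappa$.

Now let $0<\delta\le1/K$. By (F2), $\P[D(u_H)\ne D(u_H-\delta)]=\psi(u_H-\delta,\delta)\le m(\delta)$. With (\ref{poly}) and Markov's inequality,
\[
\P[D(u_H)\ge k]\le(K\delta)^\kappa+(4a/\delta)^{4a}/k.
\]
For large $k$, the choice $\delta=k^{-1/(8a)}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
By Theorem \ref{thm:finite}(b), $s_{H_N}\to s_H$. Fix $s<s_H$. By (\ref{poly}) and (\ref{m3}), each moment of $D(s)$ on $H_N$ is bounded for large $N$. Let $F$ be either $C^N(s)$ or $A(n)\1\{C^N(s)\ge n\}$. Both are determined by the positions and values of the fitnesses $\le s$, and both lie between $0$ and $C^N(s)$. So (\ref{renewal}) applies, and the sum there is at most $KD^2$. By (F3) and uniform integrability, $\E F$ has a finite limit as $N\to\infty$.

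For any $s<1$, (\ref{renewal}) gives $\P[C^N(s)=0]=1/\E D(s)\le K/\E S(s)$, with expectations on $H_N$. By stationarity and (F1), $(1-s)^{Kn}\,\P[C^N(s)\le n]\le\P[C^N(s)=0]$. Using (F3), we conclude that
\begin{equation}\label{escape}
\limsup_N\P[C^N(s)\le n]\le\frac{K(1-s)^{-Kn}}{\E S(s)},
\end{equation}
where the last expectation is on $H$. The right side vanishes for $s\ge s_H$, which completes (a). It also tends to $0$ as $s\uparrow s_H$. Since $\E[A(n);C^N(s)\ge n]$ converges for each $s<s_H$, it follows that $\lim_NG_N(n)$ exists.

In one stationary step, $A(C^N(s))$ fitnesses $\le s$ are removed and on average $Ks$ are created. Thus $\E A(C^N(s))=Ks$. As $A$ is nondecreasing with values in $[0,K]$,
\begin{equation}\label{balance}
s-\P[C^N(s)>n]\le G_N(n)\le s+\P[C^N(s)<n].
\end{equation}
For $s<s_H$, the left inequality and (a) give $s^*\ge s$. For $s=s_H$, the right inequality and (\ref{escape}) give $s^*\le s_H$. So $s^*=s_H$.

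By Theorem \ref{thm:finite}(a) with $k=1,2$, we have $C^N(s)/N\to(s-s_H)^+/(1-s_H)$ in $L^2$. Apply (\ref{balance}) with $n=\lceil xN\rceil$ and with $s$ on either side of $s_H+(1-s_H)x$. This gives (\ref{linear}). The last assertion of the theorem follows from Theorem \ref{thm:threshold} and Corollary \ref{cor:law}.
\end{proof}

\section{Appendix: Overlaps on transitive graphs}\label{sec:app}

Let $\Gamma$ be the automorphism group of a transitive graph $H$, with the topology of pointwise convergence. It is locally compact, and the stabilizers $\Gamma_y$ are compact and open; see \cite[Chapter 8]{lp}. Let $\mu$ be the left Haar measure with $\mu(\Gamma_o)=1$, and put $\rho(y)=\mu(\Gamma_y)$. By left invariance, $\mu\{\gamma:\gamma y=x\}=\rho(y)$ for all $x$ and $y$. The law of $\gamma_x$ is the restriction of $\mu$ to $\{\gamma:\gamma o=x\}$.

Right translation by $\gamma^{-1}$ multiplies $\mu$ by a constant. Since $\Gamma_{\gamma y}=\gamma\Gamma_y\gamma^{-1}$, that constant is $\rho(\gamma o)$, and
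\begin{equation}\label{modular}
\rho(\gamma y)=\rho(\gamma o)\rho(y).
\end{equation}

\begin{theo}\label{thm:overlap}
Let $A$ and $B$ be finite nonempty sets of sites with $|A|\le|B|$ and $|A|\le2N/3$. Suppose that $B$ is a union of sets $\Lambda(y)$. Then
\[
\sum_{x\in A}\E|\gamma_xB\setminus A|\ge\frac{|A||B|}{16K^4}.
\]
\end{theo}

On $\Z^d$, H\'enard \cite{h1} proved such a bound using the lexicographic order. Case 1 below is his argument, with $\rho$ supplying the order. In general there is no invariant order, and the bound fails for unrestricted $B$: in a Cayley graph whose automorphisms are its translations, take $A=B$ to be a finite subgroup. Case 2 shows that this kind of obstruction is the only one, by adapting the classical argument that an almost invariant set is close to a subgroup (see \cite{fournier}). The hypothesis on $B$ then excludes it.

\begin{proof}
We first note the following.

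\smallskip
\noindent$(\dagger)$ \emph{If a $\Gamma$-invariant equivalence relation on $V$ has more than one class, then at least $|B|/K^2$ points of $B$ are not equivalent to $o$.}
\smallskip

Indeed, by connectivity some edge joins two classes. By transitivity every $\Lambda(y)$ meets two classes, and so contains a point not equivalent to $o$. The set $B$ contains $\Lambda(y)$ for at least $|B|/K$ sites $y$, and each site lies in $\Lambda(y)$ for exactly $K$ sites $y$. This proves $(\dagger)$.

\emph{Case 1: $\rho$ is not constant.} By (\ref{modular}), the relation $\rho(x)=\rho(y)$ is invariant. By $(\dagger)$, one of the sets $\{y\in B:\rho(y)>1\}$ and $\{y\in B:\rho(y)<1\}$ has at least $|B|/(2K^2)$ elements. Suppose that it is the first, and call it $B_+$; the other case is symmetric.

Let $x$ be one of the $\lceil|A|/(4K^2)\rceil$ points of $A$ with the largest values of $\rho$. Fewer than $|A|/(4K^2)\le|B|/(4K^2)$ points of $A$ have $\rho>\rho(x)$. By (\ref{modular}), every point of $\gamma_xB_+$ has $\rho>\rho(x)$. So $|\gamma_xB\setminus A|\ge|B|/(4K^2)$, and summing over these $x$ gives the result.

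\emph{Case 2: $\rho\equiv1$.} Now $\mu$ is also right-invariant. The sets $E_y=\{\gamma:\gamma y\in A\}$ all have measure $|A|$, so
\[
d(x,y)=\frac{\mu(E_x\setminus E_y)}{|A|}=\frac{\mu(E_x\triangle E_y)}{2|A|}
\]
is a $\Gamma$-invariant pseudometric with values in $[0,1]$. Each $\gamma$ lies in exactly $|A|$ of the sets $E_y$, so $\sum_y(1-d(x,y))=|A|$. Hence a closed $d$-ball of radius $r<1$ has at most $|A|/(1-r)$ points. The sum to be estimated equals
\[
\int_{E_o}|\gamma B\setminus A|\,\mu(\ud\gamma)=|A|\sum_{y\in B}d(o,y).
\]

Suppose, for a contradiction, that $\sum_{y\in B}d(o,y)<|B|/(16K^4)$. By Markov's inequality, more than two thirds of the points of $B$ have $d(o,y)\le1/20$. By invariance, every ball of radius $1/20$ then has more than $2|A|/3$ points.

If $d(x,y)\le1/5$, the balls of radius $1/20$ about $x$ and $y$ both lie in the ball of radius $1/4$ about $x$. That ball has at most $4|A|/3$ points, so the two small balls meet, and $d(x,y)\le1/10$. It follows that $d(x,y)\le1/5$ is an invariant equivalence relation. Its classes have at most $5|A|/4<N$ points, so there is more than one. Now $(\dagger)$ gives $\sum_{y\in B}d(o,y)\ge|B|/(5K^2)$, which is a contradiction.
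\end{proof}

\end{document}
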